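# Closed G₂-structures without torsion-free ones: arbitrary fundamental groups and unbounded Betti numbers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A G₂-structure on a 7-manifold is a positive 3-form φ. It is *closed* if dφ=0, and *torsion-free* if also d∗φ=0. Cohomology has real coefficients unless stated otherwise, and we write $Q_\varphi(\alpha)=\int\alpha^2\wedge\varphi$ for $\alpha\in H^2$.

By results of Joyce and Baraglia, a compact manifold (M,φ) with holonomy G₂ satisfies:

- **(P1)** π₁(M) is finite.
- **(P2)** $\int p_1(M)\wedge\varphi<0$, and $Q_\varphi$ is negative definite.
- **(P3)** M does not fibre over a 3-manifold.

**Previous results.** Compact manifolds with a closed G₂-structure but no torsion-free one were first found by Fernández [Fe]. Examples with b₁=1 are due to Fernández–Fino–Kovalev–Muñoz [FFKM] and Martín-Merchán [M1]. In [M2], Martín-Merchán constructed nine manifolds with closed G₂-structures satisfying (P1)–(P3). They have b₂≤8 and fundamental group 1, ℤ₂ or ℤ₃.

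She did not exclude holonomy G₂ metrics on these manifolds. She also recorded the open problem of whether a simply connected compact manifold can carry a closed G₂-structure but no torsion-free one. I know of no later solution; see [FF, YZ] for recent context.

**New results.**

**Theorem 1.** *For every even k≥2 there are compact 7-manifolds $M_k$ and $M_k^*$ with closed G₂-structures satisfying (P1), (P2) and (P3), such that:*

1. *$M_k$ is simply connected and $b_2(M_k)=2k+9$.*
2. *$\pi_1(M_k^*)=\mathbb Z_2$ and $b_2(M_k^*)=2k+7$. Neither $M_k^*$ nor its universal cover admits any torsion-free G₂-structure.*

**Theorem 2.** *For every finitely presented group G there are compact 7-manifolds with fundamental group G and arbitrarily large b₂ that admit a closed G₂-structure but no torsion-free G₂-structure.*

Theorem 1 extends the main theorem of [M2] to infinitely many homotopy types. It also shows that a closed G₂-structure satisfying (P1)–(P3) does not force a holonomy G₂ metric to exist. Either theorem solves the open problem above.

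The obstruction for $M_k^*$ is that (P2) fails on its double cover, for every class in H³. We do not decide whether the manifolds $M_k$ admit holonomy G₂ metrics.

**Method.** We construct closed G₂-cobordisms with T²-symmetry in which a circle collapses along 3-tori. The reduced 2-forms move piecewise linearly, as in McDuff's non-Hamiltonian circle action [Mc], and the local model is the Gibbons–Hawking ansatz. The main point is that this motion can be steered freely.

For Theorem 2 we use these cobordisms to fill the cusps of quotients of Bryant's homogeneous example [Br]. The use of hyperbolic geometry to realise all groups is inspired by Fine–Panov [FP].

### Results used

**(A)** [Jo, Chapter 10]. If a compact manifold has a torsion-free G₂-structure φ, then b₁≤7 and $Q_\varphi$ has signature (b₁, b₂−b₁). Hence a subspace of H² on which all products vanish has dimension at most b₁.

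**(B)** [M1, §§3–4], [M2, §§3–4]. Let (M′,φ) be compact with a closed G₂-structure. Let κ be an involution preserving φ whose fixed set is a union of 3-tori $L_i$. Then O=M′/κ has a fibrewise Eguchi–Hanson resolution M. For small s>0 it carries closed G₂-structures $\varphi_s$, equal to φ outside a small neighbourhood of the exceptional set. One has π₁(M)=π₁(O) and
$$H^*(M)=H^*(O)\oplus\bigoplus_i H^{*-2}(L_i).$$
The formulas there for the product, for $[\varphi_s]$ and for p₁ give, as s→0,
$$Q_{\varphi_s}\to Q_\varphi|_{H^2(O)}\oplus\bigoplus_i\langle-2\operatorname{vol}L_i\rangle,\qquad
\int_Mp_1\wedge\varphi_s\to\tfrac12\int_{M'}p_1\wedge\varphi-3\sum_i\operatorname{vol}L_i .$$

**(C)** [Ba], as stated in [M2, §5.3]. A compact 7-manifold with finite π₁ and b₃≥2 satisfies (P3).

## 2. Collapsing a circle

Let X be an oriented 4-torus and H=H²(X) its space of constant 2-forms. The product $\alpha\cdot\beta=\int_X\alpha\wedge\beta$ has signature (3,3). Write $H_{\mathbb Z}$ for the integral classes, and abbreviate $dy_i\wedge dy_j$ to $dy_{ij}$.

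Let P→X be a principal $(\mathbb R/\mathbb Z)^2$-bundle with connection (θ¹,θ²) and constant curvatures $F_i=d\theta^i\in H_{\mathbb Z}$. On the product of an interval with P, consider
$$\varphi=dt\wedge\theta^1\wedge\theta^2+\theta^1\wedge\omega_1+\theta^2\wedge\omega_2+dt\wedge\omega_3,\qquad \omega_i=\omega_i(t)\in H.\tag{1}$$
Compare [AS]. Direct differentiation shows that φ is closed exactly when
$$\omega_1'=-F_2,\qquad \omega_2'=F_1,\qquad F_1\cdot\omega_1+F_2\cdot\omega_2=0.\tag{2}$$

Suppose ω₁, ω₂ span a positive 2-plane. The forms ω₃ completing them to a basis of a positive 3-plane make up two opposite open convex cones. By the standard linear algebra of positive triples [Do], (1) is a G₂-form exactly for ω₃ in one of these cones. We call such ω₃ *admissible*.

A closed G₂-structure of the form (1) is a *collar*. Since (2) does not involve ω₃, convexity lets us choose and interpolate admissible forms ω₃(t) freely. We therefore ignore ω₃ when gluing collars.

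Fix σ∈H with σ²>0. A collar is *σ-adapted* if ω₁=f(t)σ with f>0, and ω₂(t)⊥σ. Then f is affine, F₂=−f′σ and F₁⊥σ.

**Lemma 3.** *Take a σ-adapted collar defined near t₀, and a primitive $c\in H_{\mathbb Z}$ with*
$$c^2=0,\qquad c\cdot\sigma=0,\qquad c\cdot\omega_2(t_0)>0 .$$
*For all small δ>0 there is a compact cobordism C with a T²-invariant closed G₂-structure φ and quotient [t₀−δ,t₀+δ]×X, such that:*

1. *Near t₀−δ it is the given collar.*
2. *Near t₀+δ it is a σ-adapted collar. The form ω₁ and the second circle bundle with its connection are unchanged. The forms F₁ and ω₂ are replaced by F₁−c and ω₂−(t−t₀)c.*
3. *The action is free except on a 3-torus L fixed by the first circle, and $|\int_L\varphi|=c\cdot\omega_2(t_0)$. The function t is Morse–Bott with critical set L, of index and coindex 2. Contracting φ with the two generators of the action gives dt.*
4. *For any v∈ℝ⁴, the construction can be varied so as to add $\iota_vc$ to the outgoing connection θ¹.*

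*Proof.* We may assume t₀=0 and f(0)=1.

**Step 1: coordinates.** The plane ker c is σ-Lagrangian and ω₂(0)-symplectic. Its ω₂(0)-orthogonal complement is also σ-Lagrangian, because σ·ω₂(0)=0. Choose σ-dual bases of these two planes and rescale them. This gives linear coordinates with
$$\sigma=dp_1\wedge dx_1+dp_2\wedge dx_2,\qquad \omega_2(0)=b\,(dp_{12}-dx_{12}),\qquad c=a\,dp_{12},\qquad b>0 .$$
The hypothesis c·ω₂(0)>0 says that a>0. Since c is primitive and decomposable, it is the pullback of the unit area form under a linear fibration X→T² with connected fibres. The coordinates on this T² are p₁, p₂.

Write δ=εb, and put
$$p_3=-t/(\varepsilon b),\qquad \xi_1=f\,dx_1,\qquad \xi_2=f\,dx_2,\qquad \xi_3=\varepsilon b\,\theta^2 .$$
Let φ₀ be the form (1) of the given collar on |t|≤δ, taken with
$$\omega_3=-\varepsilon^{-2}b^{-1}(dx_1\wedge dp_2+dp_1\wedge dx_2).$$
Its contraction with the first generator is the closed form
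$$\varpi=-dt\wedge\theta^2+f\sigma=\sum_{i=1}^3dp_i\wedge\xi_i .$$

**Step 2: auxiliary forms, independent of ε.** Let B=T²×[−1,1], with Euclidean coordinates p₁,p₂,p₃ and origin o. Near o let U=1/(4π|p|). Let χ≥0 be a radial cut-off supported near o and equal to 1 on a smaller ball. Let j(p)=(−p₁,−p₂,p₃).

A compactly supported 3-form on int(B)∖{o} with integral zero has a compactly supported primitive. This applies to every j-anti-invariant compactly supported 3-form, since j preserves orientation.

There is a j-invariant closed 2-form F on B∖{o} with
$$F=-{*dU}\ \text{ near }o,\qquad F=0\ \text{ near }p_3=1,\qquad F=-c\ \text{ near }p_3=-1 .$$
Indeed, the flux out of o is 1, so by Stokes the derivative of any extension of these data has integral zero. Correct the extension and average over j.

The periods of F are integers. So F=dϑ for a connection ϑ on a circle bundle, which we may take to be trivial near p₃=1. Adding one point over o gives a smooth 4-manifold W→B, modelled at that point on the Hopf map ℝ⁴→ℝ³. In this model
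$$\Omega_i=\vartheta\wedge dp_i+U{*dp_i}$$
are the constant hyperkähler forms of ℝ⁴. This is the Gibbons–Hawking description of flat space.

We next choose 2-forms $S_i$ on B∖{o} with
$$dS_i=-F\wedge dp_i,\qquad S_i=U{*dp_i}\ \text{ near }o.$$
For i=1,2, the form $-F\wedge dp_i-d(\chi U{*dp_i})$ is compactly supported and anti-invariant. So $S_i$ exists, and can be taken anti-invariant and zero near ∂B.

For i=3, the form $U{*dp_3}+p_3F$ is closed near o and homogeneous of degree one. It therefore equals dβ there, with β invariant under j. Put $S_3=-p_3F+d(\chi\beta)$.

Finally, for i=1,2 the form $S_3\wedge dp_i+S_i\wedge dp_3$ is compactly supported and anti-invariant. Write it as $dR_i$ with $R_i$ compactly supported.

**Step 3: the closed form.** Take the fibre product of [−δ,δ]×P and W over B. It is smooth because the first factor submerses onto B. Let C be its quotient by the free antidiagonal action of the first circle of P and the circle of W. Define
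$$\varphi=\varphi_0+\vartheta\wedge\varpi+\sum_{i=1}^3S_i\wedge\xi_i+\varepsilon bf'\sum_{i=1}^2R_i\wedge dx_i .$$
Near the locus L lying over o, the added terms equal $\sum\Omega_i\wedge\xi_i$, so φ is smooth. Its contraction with the antidiagonal generator is ϖ−ϖ=0, so it descends to C.

We have $d\xi_3=-\varepsilon bf'\sigma$, and $d\xi_i=-\varepsilon bf'dp_3\wedge dx_i$ for i=1,2. Hence
$$d\varphi=\sum_{i=1}^3 S_i\wedge d\xi_i+\varepsilon bf'\sum_{i=1}^2 dR_i\wedge dx_i=0 .$$
Near t=−δ the added terms vanish. Near t=δ they equal $\vartheta\wedge\varpi-t\,\theta^2\wedge c$. This gives assertions 1 and 2, with outgoing connection θ¹+ϑ.

**Step 4: positivity.** Away from L put η=ε(θ¹+ϑ). For V>0 let
$$\Phi_V=\eta\wedge\sum dp_i\wedge\xi_i+V\sum\xi_i\wedge{*dp_i}-\xi_1\wedge\xi_2\wedge\xi_3 .$$
With $e=V^{-1/2}\eta$ and $q_i=V^{1/2}dp_i$, we have
$$-\Phi_V=e\wedge\sum\xi_i\wedge q_i+\operatorname{Re}\bigwedge_i(\xi_i+\sqrt{-1}\,q_i).$$
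So $\Phi_V$ is a G₂-form with orthonormal coframe $e,\xi_i,q_i$. On the other hand,
$$\varepsilon\varphi=\eta\wedge\varpi+\xi_3\wedge(dp_{12}-dx_{12}-\varepsilon p_3F_1)+\sum_{i=1}^2dx_i\wedge{*dp_i}+\varepsilon\sum_{i=1}^3 S_i\wedge\xi_i+\varepsilon^2bf'\sum_{i=1}^2 R_i\wedge dx_i .$$

Take V=1+εχU. We have f=1+O(ε), and the forms $S_i-\chi U{*dp_i}$ are bounded. So $\varepsilon\varphi-\Phi_V$ is a combination of monomials in the $dp_i$ and $\xi_i$ whose coefficients are O(ε), uniformly on C∖L. These monomials have norm at most 1, because V≥1. Positivity is an open condition, so φ is a G₂-form on C∖L for small ε.

At points of L, both p₃ and all $dp_i$ vanish. There
$$\varepsilon\varphi=\varepsilon\sum\Omega_i\wedge\xi_i-\xi_1\wedge\xi_2\wedge\xi_3 .$$
This expression is a constant form on ℝ⁴×ℝ³. Away from the origin of ℝ⁴ it equals $\Phi_V$ with η=εϑ and V=εU. So it too is a G₂-form.

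**Step 5: the remaining assertions.** The locus L is a circle bundle over a fibre of X→T². It is flat because F₂·c=0, so it is a 3-torus, and $\varphi|_L=\theta^2\wedge\omega_2(0)$. In the Hopf model, p₃ is a nondegenerate quadratic form of signature (2,2). Contracting ϖ with the second generator gives dt. This proves assertion 3.

Moving the point o translates the added circle bundle, whose outgoing curvature is −c. Translation by v changes its connection by $\pm\iota_vc$, up to isomorphism. This proves assertion 4. ∎

By assertion 3, each boundary component surjects onto π₁(C), and the first circle is null-homotopic in C.

## 3. Steering, and simply connected caps

Let σ∈H be rational with σ²>0. The lattice $\Lambda=\sigma^\perp\cap H_{\mathbb Z}$ has signature (2,3). Hence the set
$$\mathcal P=\{\omega\in\sigma^\perp:\omega^2>0\}$$
is connected.

The lattice Λ is generated by null vectors. Indeed, in a suitable integral basis σ is proportional to $dy_{12}+m\,dy_{34}$ with m a positive integer. Then Λ is generated by
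$$dy_{13},\quad dy_{42},\quad dy_{14},\quad dy_{23},\quad dy_{12}-m\,dy_{34}+dy_{13}+m\,dy_{42}.$$

A *trajectory* is a continuous piecewise linear path ω(t) in 𝒫 with velocities in Λ, subject to the following rule. At each of its finitely many kinks $t_j$, the velocity jumps by $-c_j$, where $c_j\in\Lambda$ is primitive and null, and $c_j\cdot\omega(t_j)>0$.

**Lemma 4.** *Let ω⁰,ω¹∈𝒫, v∈Λ and T>0. There is a trajectory of duration T that starts at ω⁰ with velocity v and ends at rest at ω¹. It can be chosen to have two kinks with $c_i\cdot c_j\ne0$.*

*Proof.* Call two points of 𝒫 equivalent if they are joined, from rest to rest, by trajectories of arbitrarily short duration. This is an equivalence relation. We first show that it has only one class.

Let a,b∈Λ be primitive null vectors with a·b>0. Call (a,b) *suited* to ω if
$$\omega=x_0a+y_0b+w,\qquad x_0,y_0>0,\qquad w\perp a,b,\qquad w^2>0 .$$
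Given x₁,y₁<0, choose a piecewise linear function x(t) on an arbitrarily short interval about 0, as follows:

- it starts at rest at x₀, vanishes at t=0, and ends at rest at x₁;
- its slope drops by 1 at N negative times, and rises by 1 at N positive times.

This is possible for large N. Choose y(t) likewise, with different kink times.

The path x(t)a+y(t)b+w stays in 𝒫, because xy≥0. Its kinks are a or b while x,y>0, and −a or −b while x,y<0. So it is a trajectory. Repeating the construction with (−a,−b) shows that ω is equivalent to x₂a+y₂b+w for all x₂,y₂>0.

Every ω∈𝒫 has a suited pair of real null vectors. To find one, write ω=e₁+e₂ with e₁,e₂ positive and orthogonal. Take a,b=e₁±n, where n⊥e₁,e₂ and n²=−e₁².

Being suited is an open condition. Rational null vectors are dense in the null cone, since this quadric has a rational point. So there are five suited integral pairs $(a_i,b_i)$ such that the $a_i$ form a basis of σ^⊥. They remain suited near ω. Moving along the $a_i$ in turn shows that equivalence classes are open. As 𝒫 is connected, there is one class.

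Now write v=c₁+…+c_r with each $c_j\in\Lambda$ primitive and null. By the first part there is a trajectory γ that starts at ω⁰, is constant before time 0 and after time 1, and satisfies $c_j\cdot\gamma(s_j)>0$ at some distinct times $s_j\in(0,1)$. For a large integer K and generic $\delta_i\in(0,1/K)$, put
$$\omega(t)=\frac1K\sum_{i=1}^K\gamma(Kt-\delta_i)+tv-\sum_j\max(t-s_j/K,\,0)\,c_j,\qquad 0\le t\le 2/K .$$
Its kink times are distinct, and its velocity jumps are those of γ together with the $-c_j$. Also ω(t)=γ(Kt)+O(1/K) uniformly. So for large K it is a trajectory. It starts at ω⁰ with velocity v and ends at rest.

Continue to ω¹ using the first part. We may include a move along a suited pair, and then wait until time T. ∎

**Corollary 5.** *A σ-adapted collar, with σ rational, can be continued in arbitrarily short time by a closed G₂-cobordism that collapses the first circle and leaves ω₁ and θ² unchanged. At the far end, ω₂ is any prescribed element of 𝒫, and θ¹ is the trivial connection on the trivial bundle.*

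*Proof.* Apply Lemma 4 with v=F₁. Use (1) between the kinks and Lemma 3 at the kinks. The final connection θ¹ is flat. If $c_i\cdot c_j\neq0$, then the forms $\iota_vc_i+\iota_{v'}c_j$ exhaust the constant 1-forms on X. So Lemma 3(4) lets us make the holonomy trivial. ∎

The substitution (θ¹,θ²,ω₁,ω₂)↦(θ²,−θ¹,ω₂,−ω₁) preserves (1). Hence the corollary also holds with the two circles interchanged.

The *standard collar* has P=𝕋=ℝ⁶/ℤ⁶, with coordinates z₁,z₂,y₁,…,y₄, and
$$\theta^i=dz_i,\qquad \omega_1^0=dy_{12}+dy_{34},\qquad \omega_2^0=dy_{13}+dy_{42},\qquad \omega_3^0=-dy_{14}-dy_{23}.$$
In the coordinates Z₁=z₁+iz₂, Z₂=y₁−iy₄, Z₃=y₂−iy₃, its 3-form is
$$dt\wedge\tfrac i2\sum dZ_j\wedge d\bar Z_j+\operatorname{Re}(dZ_1\wedge dZ_2\wedge dZ_3).$$
This is invariant under cyclic permutations of the $Z_j$, and under $(t,Z)\mapsto(-t,\bar Z)$.

Apply (B) to this involution of (ℝ/ℤ)×𝕋, and cut the result in half. We obtain a compact manifold K₀ with a closed G₂-structure, bounded by the standard collar. Its fundamental group is that of T³×(T³/±1), namely ℤ³, generated by the circles z₁,y₁,y₂. The circles z₂,y₃,y₄ are null-homotopic in K₀.

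**Proposition 6.** *Consider a collar with $\omega_i=f_i(t)\sigma_i$ for i=1,2, where $f_i>0$ and σ₁,σ₂ are rational and orthogonal. For every n≥1 it can be capped off, in the direction of increasing t, by a compact simply connected manifold K with a closed G₂-structure. Moreover, there are 6n closed 2-forms supported in the interior of K that are independent in H²(K) and have all wedge products zero.*

*Proof.* Identify X with ℝ⁴/ℤ⁴, preserving orientation. Since H has three positive directions, there is a rational u with u²>0 orthogonal to both σ₁ and $\omega_1^0$. Apply Corollary 5 three times: move ω₂ to u, then ω₁ to $\omega_1^0$, then ω₂ to $\omega_2^0$. This gives a cobordism Y₀ to the standard collar in which both circles collapse.

The same procedure gives a cobordism Y₁ from the standard collar to itself. Projection to the (Z₂,Z₃)-torus is an isomorphism on π₁(Y₁). Let Y₂ and Y₃ be the cyclic permutations of Y₁, and let Y be the concatenation Y₁Y₂Y₃. By van Kampen's theorem Y is simply connected.

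Let K consist of Y₀, then n+1 copies of Y, then K₀. The groups π₁(Y₀) and π₁(K₀) are generated by the tori adjacent to the copies of Y. So K is simply connected.

There are n tori 𝕋 between consecutive copies of Y, and they cut K into simply connected pieces. By Mayer–Vietoris, $H^1(\mathbb T)^{\oplus n}$ injects into H²(K). The image is represented by forms ρ(t)dt∧β, with ρ a bump function and β a constant 1-form. All products of such forms vanish. ∎

## 4. Proof of Theorem 1

### Construction

On X=ℝ⁴/ℤ⁴ put
$$\sigma=dy_{12}+dy_{34},\quad \nu=dy_{12}-dy_{34},\quad w=dy_{14}+dy_{23},\quad a=dy_{13},\quad b=dy_{42}.$$
Choose times $-1<t_1<\dots<t_{2k}<0$. Let $c_j=a$ for j≤k and $c_j=b$ for j>k. For a constant λ>0, to be fixed later, set
$$\omega_1=\lambda\sigma,\qquad \omega_2(t)=w+\sum_j\min(|t|,|t_j|)\,c_j,\qquad -1\le t\le0 .$$
Since a·b=1, the path ω₂ is a trajectory with kinks $c_j$.

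Start at t=−1 with 𝕋 and $\theta^i=dz_i$. Lemma 3 gives a closed G₂-cobordism Y from 𝕋 to a bundle P at t=0. There θ²=dz₂, F₁=−k(a+b) and ω₂=w+tF₁. Projection to the coordinates (y,z₂) gives π₁(Y)=ℤ⁵.

By Lemma 3(4), we may prescribe any connection with curvature F₁ at t=0. Take the first circle bundle of P to be the quotient by ℤ⁵ of the group ℝ⁴×ℝ with product
$$(y,z_1)(y',z_1')=\big(y+y',\ z_1+z_1'-\tfrac12F_1(y,y')\big),$$
and take $\theta^1=dz_1+\tfrac12F_1(y,dy)$. Here ℤ⁵ is a subgroup because k is even.

Put A₀y=(y₁,y₂,−y₃,−y₄) and A₁y=(y₃,−y₄,y₁,−y₂). They act on 2-forms as follows.

- The +1-eigenspace of A₀ is ⟨σ,ν⟩. Its −1-eigenspace has signature (2,2) and contains a,b,w.
- A₁ fixes ν and w, and negates σ, a and b.

For e∈{0,½} define involutions
$$\tau_0(z_1,z_2,y)=(z_1,-z_2,A_0y)\ \text{ on }\mathbb T,\qquad \tau_1(z_1,z_2,y)=(-z_1,z_2+e,A_1y)\ \text{ on }P .$$
Near t=−1 choose a constant admissible ω₃ in the −1-eigenspace of A₀. Near t=0 choose ω₃=±(a+b), with the admissible sign. Then each $\tau_i$, combined with the reflection of t in the corresponding endpoint, preserves (1).

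Glue two copies of Y by τ₀ and τ₁. The result is a compact manifold M′ with a closed G₂-structure, which is preserved by the involution κ exchanging the copies.

The involution τ₀ fixes eight 3-tori, each of volume λ. The involution τ₁ fixes two 3-tori if e=0, and is free if e=½. Let M be the resolution of O=M′/κ given by (B). Set $M_k=M$ when e=0, and $M_k^*=M$ when e=½.

### Fundamental groups and non-existence

Let E=K₀∪Y be the manifold obtained by folding and resolving only the end t=−1. Then π₁(E)=ℤ², generated by y₁ and y₂. Put $\widehat M=E\cup_{\tau_1}E$.

The group $\pi_1(\widehat M)$ is a quotient of π₁(P). The first copy of E kills z₁,z₂,y₃,y₄, and the second kills y₁,y₂. So $\widehat M$ is simply connected.

If e=½, then $\widehat M$ is a double cover of $M_k^*$. If e=0, then $M_k$ resolves the quotient of $\widehat M$ by an involution with fixed points, so it is simply connected. This gives (P1). By (B), b₃(M)≥24, so (C) gives (P3).

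Now split $\widehat M=K_0\cup_{\mathbb T}(Y\cup_{\tau_1}E)$. The first piece has b₁=3. The second has b₁≤2, since π₁(P) surjects onto π₁(Y). As b₁(𝕋)=6, the Mayer–Vietoris map $H^1(\mathbb T)\to H^2(\widehat M)$ is nonzero. Classes in its image have square zero.

By (A), $\widehat M$ has no torsion-free G₂-structure. Hence neither does $M_k^*$.

### The quadratic form

We first compute H²(Y). The Gysin sequence gives
$$H^2(P)=H/\mathbb RF_1\ \oplus\ H^1(X)\wedge dz_2,$$
which has dimension 9. By Lemma 3(3), b₂(Y)≤2k+9.

Take u₀∈H and $h_1,\dots,h_{2k}\in\mathbb R$. Choose a smooth function h(t) that vanishes near both ends and equals $h_j$ on a neighbourhood of the j-th cobordism $C_j$ from Lemma 3. Outside the $C_j$ define
$$u(t)=u_0+\sum_{t_j<t}h_jc_j,\qquad \alpha=u+d(h\theta^1).$$
At the two ends of $C_j$, the form α is the pullback of the same element $u+h_jF_1$ of H. So α extends to a closed form on Y. Its class depends only on u₀ and the $h_j$. Adding 1 to every $h_j$ changes α by an exact form $d((h_*-1)\theta^1)$, where $h_*=1$ on an interval covering all the $C_j$.

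Consider the classes α+β∧dz₂ with β∈H¹(X). Restriction to 𝕋 recovers u₀ and β. The first circle sweeps out a 2-sphere over an arc joining consecutive fixed tori, and the period over this sphere is $\pm(h_{j+1}-h_j)$. So these classes span a space of dimension 10+(2k−1), which must be all of H²(Y).

The space O is Y with its two ends folded by τ₀ and τ₁. Writing a superscript minus for anti-invariant parts, Mayer–Vietoris gives an exact sequence
$$H^1(Y)\to H^1(\mathbb T)^-\oplus H^1(P)^-\to H^2(O)\to H^2(Y)\to H^2(\mathbb T)^-\oplus H^2(P)^- .$$
No nonzero combination of the $dy_i$ and dz₂ is invariant at both ends. So the first map is injective. Its source has dimension 5 and its target has dimension 3+2, so it is an isomorphism. Thus H²(O) consists of the classes on Y whose restrictions to both ends are invariant.

Invariance forces $A_0^*\beta=-\beta$ and $A_1^*\beta=\beta$, so β=0. At t=−1 it also forces u₀∈⟨σ,ν⟩. Normalise the $h_j$ so that $\sum_{j\le k}h_j=0$. The remaining condition is that u(0) be A₁-invariant modulo a+b. Therefore H²(O) is parametrised by
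$$u_0=r\nu\quad(r\in\mathbb R),\qquad \sum_{j\le k}h_j=\sum_{j>k}h_j=0 .\tag{3}$$
Hence b₂(O)=2k−1, and (B) gives the stated values of b₂(M).

Under (3), the form α equals rν near both ends, so it descends to O. Put g=u+hF₁. By (1) and Lemma 3(3),
$$Q_\varphi(\alpha)=\int_{-1}^0\big(g^2+2h'\,g\cdot\omega_2\big)\,dt .$$
Between the kinks, (2) shows that the integrand equals
$$u^2+\big(2h\,u\cdot\omega_2+h^2F_1\cdot\omega_2\big)' .$$
The expression in parentheses vanishes at both ends, and jumps by $h_j^2\,c_j\cdot\omega_2(t_j)$ at $t_j$. By (3), u(t) is always rν plus a multiple of a or a multiple of b. So u²=−2r², and
$$Q_\varphi(\alpha)=-2r^2-\sum_jh_j^2\;c_j\cdot\omega_2(t_j).$$
This is negative definite. By (B), so is $Q_{\varphi_s}$ for small s.

### The Pontryagin class

Remove from M′ the 4k tori L on which a circle collapses. On each copy of Y, what remains has the coframe $(\theta^1,\theta^2,dt,dy_i)$. The gluing maps act on this coframe by constant matrices. So the tangent bundle is flat away from the tori L, and
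$$p_1(M')=\sum_L n_L\,\mathrm{PD}[L].$$
Up to sign, $n_L$ is the relative Pontryagin number of the coframe $(\vartheta,dp_1,dp_2,dp_3)$ on ℝ⁴∖0. This is a universal constant.

By Lemma 3(3), the integrals $|\int_L\varphi|$ do not depend on λ. Hence $\int_{M'}p_1\wedge\varphi$ is bounded independently of λ. In (B), the eight tori fixed by τ₀ contribute −24λ, and any other fixed tori contribute negatively. Taking λ large and then s small gives $\int_Mp_1\wedge\varphi_s<0$.

This proves (P2) and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

**Proposition 7.** *For every finitely presented group G there is a torsion-free subgroup Γ of finite index in SL(2,ℤ[i]) whose cusp stabilisers are unipotent, and whose quotient by the subgroup they generate is G.*

*Proof.* **Step 1: curves.** As in [Go], write G as the quotient of the fundamental group of a closed oriented surface Σ by finitely many immersed closed curves. Take each curve twice, and add two null-homotopic curves. Call the resulting curves $\gamma_1,\dots,\gamma_m$, with the two added ones last.

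After a homotopy, their union is a connected 4-valent graph 𝒢 whose complementary regions are discs. This union is null-homologous mod 2, so the regions have a black and white checkerboard colouring. We claim:

> (∗) The boundaries of the regions of one colour, together with any m−1 of the curves, are independent in H₁(𝒢;ℤ₂).

Indeed, a relation gives a set of edges that is both a union of curves and a union of boundaries of regions of that colour. At each vertex, such a set contains all four half-edges or none. So it is empty or all of 𝒢. The second case is excluded because one curve is omitted.

**Step 2: a hyperbolic manifold.** We use the construction of Costantino–Thurston [CT]. Colour the faces of a regular ideal octahedron alternately red and blue. Let D be its double along the red faces.

Topologically, D is the complement of a neighbourhood of a planar tetrahedral graph K₄ in S³. Its boundary consists of four totally geodesic thrice-punctured spheres, one for each vertex of K₄. It has six annular cusps, one for each edge. The meridians of the edges are parabolic.

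Take one copy of D for each vertex of 𝒢, and label the vertices of K₄ by the four half-edges there. The edges of K₄ then correspond to the two black corners, the two white corners and the two strands.

For each edge of 𝒢, glue the two corresponding punctured spheres by the orientation-reversing isometry that matches the labels black, white and strand. Symmetric horoball neighbourhoods match under these gluings. So we obtain a complete oriented hyperbolic manifold N of finite volume, with a map N→𝒢.

The cusps of N correspond to the regions and the curves. Each cusp group is generated by a meridian and a longitude. The longitude projects to the boundary of the region, or to the curve.

Place the vertices of the octahedron at ∞, 0, 1, 1+i, i, (1+i)/2. Its face reflections and colour-preserving symmetries generate the same group as
$$z\mapsto\bar z,\quad -\bar z,\quad 1-\bar z,\quad i+\bar z,\quad 1/\bar z .$$
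Each of these has the form $z\mapsto g\bar z$ with g∈SL(2,ℤ[i]). Every isometry between faces of the same colour extends to a colour-preserving symmetry. Hence π₁(N) is a subgroup of PSL(2,ℤ[i]). It has finite index because N has finite volume.

**Step 3: signs.** A lift of the holonomy to SL(2,ℤ[i]) defines a character χ on each cusp group, namely the sign of the trace. We will pass to a double cover on which all these characters are trivial.

The group π₁(D) is free, so it lifts. On each punctured sphere, the three meridian signs have product −1 for every lift. This follows from the standard generators, since
$$\operatorname{tr}\begin{pmatrix}1&2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-2&1\end{pmatrix}=-2 .$$
So the set of negative edges of K₄ has odd valence at each vertex.

Twisting the lift by H¹(D;ℤ₂) changes this set by an arbitrary cycle of K₄. We can therefore arrange that exactly the two black corners are negative. These lifts agree on the glued spheres, so they extend to a lift of π₁(N).

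By (∗), we can twist this lift by a class in H¹(𝒢;ℤ₂) so that
$$\chi\text{ is trivial on the white cusps and on the cusps of }\gamma_1,\dots,\gamma_{m-1}.$$

The four corners form a cycle in each K₄. Hence there is a homomorphism μ:π₁(N)→{±1} that is −1 on the meridians of regions and +1 on the meridians of curves. It agrees with χ on the meridians of black regions and of curves. By (∗) again, we can twist μ by a class in H¹(𝒢;ℤ₂) so that
$$\mu=\chi\text{ on the black cusps and on the cusps of all }\gamma_i\text{ with }i\ne m-1 .$$
On every cusp, χ is now trivial on ker μ. Let Γ be the lift of ker μ. It is torsion-free, and its cusp stabilisers are unipotent.

**Step 4: the quotient.** In the double cover defined by μ, the preimage of each punctured sphere is connected. The preimage of D is a graph complement in the double cover of S³ branched along an unknot, and that cover is again S³. So its fundamental group is normally generated by meridians. Killing all meridians in Γ therefore gives π₁(𝒢).

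The cusp of a region has a longitude in ker μ, because μ is nontrivial on its meridian. On the cusps of $\gamma_1,\dots,\gamma_{m-2}$ we have μ=χ=1. The last two curves contribute only powers of loops that are null-homotopic in Σ. So killing all cusp groups gives
$$\pi_1(\Sigma)/\langle\!\langle\gamma_1,\dots,\gamma_{m-2}\rangle\!\rangle=G.\qquad∎$$

*Proof of Theorem 2.* Identify hyperbolic space ℍ³ with the space of positive Hermitian forms h of determinant 1 on ℂ². On ℍ³×ℂ² consider the SL(2,ℂ)-invariant 2-form
$$\Theta=\tfrac i2\sum h_{jk}\,d\zeta_j\wedge d\bar\zeta_k .$$
At h=1 we have $d\Theta=\sum e^i\wedge\eta_i$, where $(e^i)$ is a coframe of ℍ³. The $\eta_i$ are a basis of the trace-free real (1,1)-forms, which form a definite 3-plane for the wedge product. So for one choice of sign,
$$\varphi=d\Theta\pm\mathrm{vol}_{\mathbb H^3}$$
is an invariant closed G₂-structure. This is Bryant's example [Br], written as in [Do].

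Take Γ from Proposition 7. The form φ descends to the manifold
$$M_0=\Gamma\backslash\big(\mathbb H^3\times\mathbb C^2/\mathbb Z[i]^2\big),$$
which is a T⁴-bundle over Γ∖ℍ³. We show that its ends are collars.

All cusps are equivalent under SL(2,ℤ[i]). So at any cusp we may write
$$h=r\,|\zeta_1+w\zeta_2|^2+r^{-1}|\zeta_2|^2,\qquad w\in\mathbb C,\quad r>0,$$
with r→0 at the cusp. The stabiliser is unipotent, so it acts by
$$(\zeta_1,\zeta_2,w)\mapsto(\zeta_1-\ell\zeta_2,\ \zeta_2,\ w+\ell),$$
with ℓ in a lattice Λ′⊂ℤ[i].

A level set of r is thus a principal ℂ/ℤ[i]-bundle over X=ℂ/Λ′×ℂ/ℤ[i]. It has connection and curvature
$$\theta^1-i\theta^2=d\zeta_1+w\,d\zeta_2,\qquad F_1-iF_2=dw\wedge d\zeta_2 .$$
The classes F₁ and F₂ are integral, orthogonal and positive.

Put t=−r. Then $\Theta=t\,\theta^1\wedge\theta^2-t^{-1}\tfrac i2d\zeta_2\wedge d\bar\zeta_2$. The hyperbolic volume form is a function of t times $dt\wedge\tfrac i2dw\wedge d\bar w$. Therefore φ has the form (1), with
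$$\omega_1=|t|\,F_2,\qquad \omega_2=|t|\,(-F_1),$$
and t increases towards the cusp.

Truncate each cusp and attach a cap from Proposition 6, with n≥2. We obtain a compact manifold M without boundary, carrying a closed G₂-structure.

The caps are simply connected. By van Kampen's theorem, attaching them kills exactly the normal subgroup generated by the fibre group ℤ⁴ and the cusp stabilisers. Hence π₁(M)=G.

Extend the 6n forms in one cap by zero. They span a 6n-dimensional subspace of H²(M) on which all products vanish. Since 6n>7, (A) shows that M has no torsion-free G₂-structure. Finally, b₂(M)≥6n, and n is arbitrary. ∎
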